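# Absolutely continuous spectrum for arbitrary stationary potentials on trees and in negative curvature

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that Schrödinger operators in hyperbolic geometry have purely absolutely continuous spectrum without any assumption on the correlations of the potential. On a simply connected manifold of pinched negative curvature and bounded geometry, every bounded stationary potential has purely absolutely continuous spectrum, without gaps, at all high energies. The metric may be random too. On hyperbolic space, every sufficiently small stationary potential has this property above any given energy in the interior of the free spectrum. On a regular tree we obtain Klein's theorem for all small stationary potentials, away from the centre of the band.

## 1. Introduction

Proofs of absolutely continuous spectrum for non-decaying random potentials rely on independence or on a substitute for it. On the Bethe lattice this applies to Klein's theorem [Kl], to its later proofs [FHS1, JL], and to the extensions in [KLW, AW, DS]. Aizenman, Sims and Warzel [ASW] allow weak correlations between branches and obtain an absolutely continuous component. The recent results on the hyperbolic square lattice [BO] and on $\mathbb Z^d$, $d\ge3$ [O], concern the Anderson model with independent site potentials.

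Correlations can change the spectral type. An arbitrarily weak radial random potential localizes the tree. Froese, Hasler and Spitzer [FHS2] showed that absolutely continuous spectrum survives for one strongly correlated family, the transversely two-periodic potentials, under a bound on a correlation coefficient. This raises the question of which correlations extended states can tolerate.

We show that in hyperbolic geometry they tolerate all correlations, provided the medium is statistically homogeneous. The precise condition is the mass transport principle (1) below. Our main result, Theorem 4, concerns $-\Delta+V$ on a simply connected manifold of pinched negative curvature and bounded geometry, in any dimension $d\ge2$:

*If the metric and potential are jointly stationary, $k$ is large, and $\|V\|_\infty\le k/(\log k)^{20}$, then almost surely the spectrum contains $[k^2,\infty)$ and is purely absolutely continuous in $(k^2,\infty)$.*

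No mixing is assumed, and no regularity of $V$ or of its law. The theorem covers bounded Anderson and Bernoulli potentials, bounded functions of any invariant Gibbs or Gaussian field, and periodic and limit-periodic potentials, all with the same energy threshold. It also covers the Laplacian of a random metric. On hyperbolic space it has a weak disorder version that reaches any energy above the bottom of the free spectrum. Theorem 2 is the analogue for trees. We know of no earlier result, even on trees, that gives absolutely continuous spectrum for all small stationary potentials.

Both hyperbolicity and stationarity are needed. On $\mathbb R^d$, a sum $\sum v_i(x_i)$ of independent one-dimensional Anderson potentials has pure point spectrum at every coupling. On hyperbolic space, a radial Anderson potential has no absolutely continuous spectrum. The potentials of [FHS2] single out a root and are not stationary, so that theorem and ours are complementary.

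The mechanism is as follows. A weak potential can trap a wave only by Bragg reflection, which produces a standing wave far from the source. Conservation of current forbids two such standing waves to cross at a definite angle. In a stationary medium the sources have positive density, and exponential spreading forces their waves to cross.

Several tools are borrowed. On the tree we use the weight $\mathrm{cd}$ of [FHS1, FHS2], with a strict convexity step as in [FHS1, DS, JL]. The new point there is to use both orientations of an edge in place of independence. On manifolds we use the energy functional of Rellich and Kato [Ka], in a weighted form like that of [Da]. Lemma 10 is a non-integrability statement in the spirit of [Do].

Section 3 treats the tree. Sections 4–7 treat manifolds, and Section 8 gives a deterministic consequence for closed manifolds.

## 2. Basic facts

Let $X$ be a regular tree with counting measure, or a Riemannian manifold with its volume. A random triple $(X,V,o)$, consisting of such a space, a bounded real potential and a base point, is called *stationary* if
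$$
\mathbb E\int_X f(o,y)\,dy=\mathbb E\int_X f(x,o)\,dx\tag{1}
$$
for every nonnegative measurable function $f(x,y)=f(X,V,x,y)$ invariant under isometries. This is unimodularity in the sense of [AL, AB]. It holds in the following cases.

* $X$ is a regular tree or hyperbolic space $\mathbb H^d$, and the law of $V$ is invariant under isometries.
* $X$ is the universal cover of a finite graph or closed manifold, the law of $V$ is invariant under deck transformations, and $o$ is uniform in a fundamental domain.

By (1), a property that holds almost surely at $o$ holds almost surely at almost every point.

We write $G(\lambda)=(H-\lambda)^{-1}$, with $\lambda=E+i\eta$ and $\eta>0$. We use the following criterion [Kl, S].

**Theorem 1.** *If $\mathcal I$ is an open interval and $\liminf_{\eta\downarrow0}\int_{\mathcal I}|\langle f,G(E+i\eta)f\rangle|^2dE<\infty$, then the spectral measure of $f$ is purely absolutely continuous in $\mathcal I$.*

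## 3. A regular tree with a stationary potential

Let $X$ have degree $K+1\ge3$, and let $H$ be the adjacency operator plus $V$. For a directed edge $g=(x,y)$, let $\Gamma_g$ be the forward Green's function. This is the diagonal resolvent entry at $y$ after the edge has been removed.

The successors of $g$ are the $K$ edges $(y,z)$ with $z\ne x$. Write $\mathrm{av}_g$ for the average over them, and put $m_g=\mathrm{av}_g\Gamma$. Then
$$
\Gamma_g=\phi\Big(m_g+\frac{i\eta-V(y)}K\Big),\qquad \phi(z)=\frac{-1}{Kz+E}.\tag{2}
$$
For $|E|<2\sqrt K$, the map $\phi$ is a hyperbolic rotation of the upper half plane about $z_E=(-E+i\sqrt{4K-E^2})/2K$. It preserves the convex function
$$
\mathrm{cd}(z)=|z-z_E|^2/\operatorname{Im}z .
$$

**Theorem 2.** *Let $\mathcal I$ be a compact interval in $(-2\sqrt K,2\sqrt K)\setminus\{0\}$, and let $p\ge2$. There are $a,C>0$ such that every stationary potential with $\|V\|_\infty\le a$ satisfies*
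$$
\sup_{E\in\mathcal I,\ 0<\eta\le a}\ \mathbb E\sum_{y\sim o}\mathrm{cd}(\Gamma_{(o,y)})^p\le C .
$$
*Almost surely, the spectrum of $H$ contains $\mathcal I$ and is purely absolutely continuous in its interior.*

The centre of the band must be omitted, since the alternating potential $\pm a$ opens the gap $(-a,a)$. Moment bounds of this kind are the spectral hypothesis in the quantum ergodicity theorem of [AS].

By considering separately $|m_g-z_E|\ge\frac12\operatorname{Im}z_E$ and its complement, we obtain from (2), for $a\le 1$,
$$
\mathrm{cd}(\Gamma_g)^p\le(1+C_0a)\,\mathrm{cd}(m_g)^p+C_0a .
$$
Convexity gives
$$
\mathrm{cd}(m_g)^p\le(\mathrm{av}_g\,\mathrm{cd}(\Gamma))^p\le\mathrm{av}_g\,\mathrm{cd}(\Gamma)^p.\tag{3}
$$
Hence the deficit
$$
\delta_g=(1+C_0a)\,\mathrm{av}_g\,\mathrm{cd}(\Gamma)^p+C_0a-\mathrm{cd}(\Gamma_g)^p
$$
is nonnegative, and it dominates the gaps in both inequalities of (3).

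**Lemma 3.** *There is $\kappa>0$ such that, for $E\in\mathcal I$, for $\|V\|_\infty,\eta\le a\le\kappa$, and for every edge $(x,y)$,*
$$
\kappa\,\mathrm{cd}(\Gamma_{(x,y)})^p\le1+\sum_{g\text{ ending at }x\text{ or }y}\delta_g .
$$

*Proof.* Otherwise there is a sequence of examples in which $a\to0$, $E$ converges, $t=\mathrm{cd}(\Gamma_{(x,y)})\to\infty$, and all these deficits are $o(t^p)$.

Any two edges leaving $x$ are successors of a common edge. Strict convexity of $s^p$ therefore gives $\mathrm{cd}(\Gamma_f)\sim t$ for every $f$ leaving $x$. By the definition of $\delta_g$, the same holds for every edge entering $x$. One of these is $(y,x)$, so we may repeat the argument at $y$.

Put $w_f=\Gamma_f-z_E$. For these edges $\operatorname{Im}\Gamma_f\sim|w_f|^2/t$. Near equality in the first inequality of (3) thus says
$$
|\mathrm{av}_g w|^2\sim\mathrm{av}_g|w|^2 .
$$
It follows that $w_f/w_{f'}\to1$ whenever $f,f'$ both leave $x$, or both leave $y$. Along a subsequence, all $\Gamma_f$ leaving $x$ have a common limit $\xi_x\in\mathbb R\cup\{\infty\}$. Likewise those leaving $y$ have a limit $\xi_y$.

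Apply (2) to $(x,y)$ and to $(y,x)$. This gives $\xi_x=\phi(\xi_y)$ and $\xi_y=\phi(\xi_x)$. The rotation $\phi\circ\phi$ thus fixes a boundary point, so it is the identity. Since $\phi'(z_E)=Kz_E^2$, this forces $E=0$, a contradiction. ∎

*Proof of Theorem 2.* Let $M$ be the mean of $\mathrm{cd}(\Gamma_g)^p$ for a uniformly chosen edge leaving $o$. It is finite because $\eta>0$. By (1), such means are unchanged when we reverse the edge or pass to a uniform successor. So $\delta_g$ has mean $C_0a(M+1)$, and Lemma 3 gives
$$
\kappa M\le1+2(K+1)C_0a(M+1).
$$
This bounds $M$ for small $a$.

The Schur complement formula bounds both $|G(o,o)|$ and $1/\operatorname{Im}G(o,o)$ by $C(1+\sum_{y\sim o}\mathrm{cd}(\Gamma_{(o,y)}))$. The spectral statements follow from Fatou's lemma and Theorem 1. ∎

## 4. A negatively curved manifold with a stationary potential

From now on $X$ is a smooth, complete, simply connected manifold of dimension $d\ge2$. Its sectional curvatures lie in $[-b^2,-1]$, and the first three covariant derivatives of its curvature tensor are bounded by $b$. The potential is measurable, and $H=-\Delta+V$.

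**Theorem 4.** *Let $(X,V,o)$ be stationary.*

*(i) There is $k_0=k_0(d,b)$ with the following property. If $k_1\ge k_0$ and $\|V\|_\infty\le k_1/(\log k_1)^{20}$, then almost surely the spectrum of $H$ contains $[k_1^2,\infty)$ and is purely absolutely continuous in $(k_1^2,\infty)$.*

*(ii) Let $X=\mathbb H^d$ and $E_1>(d-1)^2/4$. There is $a=a(d,E_1)>0$ such that, if $\|V\|_\infty\le a$, the same conclusions hold with $E_1$ in place of $k_1^2$.*

We use polar coordinates $(r,\theta)$ about a point $x$, with volume element $J\,dr\,d\theta$. A prime denotes $\partial_r$, and $\nabla_\perp$ is the gradient along the spheres. For $y=(r,\theta)$ we write $y_s=(r+s,\theta)$. We need three standard geometric facts.

* **(G1)** On vectors tangent to the spheres, $\coth r\le\nabla^2r\le b\coth br$.
* **(G2)** The gradient and Hessian of $\log(J/\sinh^{d-1}r)$ are uniformly bounded.
* **(G3)** Let $r_1,r_2\ge1$ be the distances from two points, and let $\vartheta$ be the angle between $\nabla r_1$ and $\nabla r_2$. For some $\alpha=\alpha(d,b)\in(0,1]$,
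$$|\nabla^2r_1-\nabla^2r_2|\le C(\vartheta^\alpha+e^{-\min(r_1,r_2)}).$$

The first is the Hessian comparison theorem. The others follow from the Riccati equation $S'+S^2+R(\cdot,\partial_r)\partial_r=0$ for $S=\nabla^2r$, and from $(\log J)'=\operatorname{tr}S$. Tangential derivatives of $S$ and $\log J$ satisfy linear equations with bounded sources, which are damped because $S\ge1$. Together with the usual expansion for $r\le1$, this gives (G2). For (G3), compare the two Riccati equations over a backward time $s\le\min(r_1,r_2)-1$. The difference is at most $C(e^{-2s}+\vartheta e^{Cs})$, and we optimize in $s$; compare [Br].

Write $\lambda=E_0+k^2+i\eta$. In case (i), $E_0=0$ and $k\ge k_1$. In case (ii), $E_0=(d-1)^2/4$ and $k\ge(E_1-E_0)^{1/2}$.

Constants $c,C$ depend on $d$ and $b$, and in case (ii) on $E_1$. Constants $c_k,C_k$ may also depend on $k$, locally uniformly. No constant depends on $\eta$ or on the law of the medium. For a small constant $\nu_0$, set
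$$
\nu=\frac{\nu_0}{\log^3(2+k)},\qquad\gamma=\nu^5,\qquad\epsilon=\nu^6,\qquad L=\Big\lceil\frac{20}\alpha\log\frac{2+k}\nu\Big\rceil .
$$
Note that $L\sqrt\nu\to0$ as $\nu_0\to0$, uniformly in $k$.

If $(H-\lambda)\psi=0$, then $u=J^{1/2}\psi$ solves
$$
u''=(\Lambda-k^2+W)u,\qquad W=V-J^{1/2}\Delta J^{-1/2}-E_0-i\eta.\tag{4}
$$
Here $\Lambda(r)$ is the operator on $L^2(d\theta)$ with quadratic form $\int|\nabla_\perp u|^2d\theta$. By (G1), $\sinh^2 r\,\Lambda$ is nonincreasing, and
$$
2\Lambda\le-\Lambda'\le C\Lambda\qquad(r\ge1).\tag{5}
$$

Let $c_d=(d-1)(d-3)/4$. By (G2), $W-c_d/\sinh^2r$ differs from $V-i\eta$ by a bounded function. In case (ii) this function vanishes, as does $\nabla_\perp J$. After fixing $\nu_0$, we can therefore choose $k_0$, respectively $a$, so that for $0<\eta\le\epsilon k/4$
$$
|W-c_d/\sinh^2r|\le\epsilon k/2,\qquad|\nabla_\perp\log J|\le\epsilon k.\tag{6}
$$
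In particular, $|W|\le\epsilon k$ for $r\ge L$. We keep $\eta$ in this range.

With norms taken in $L^2(d\theta)$, define
$$
F(r)=\|u'\|^2+k^2\|u\|^2-\langle u,\Lambda u\rangle .
$$
The role of $\mathrm{cd}$ will be played by
$$
Q(x)=\sup_\psi\frac{F(L)}{\eta\int_{r>L}|\psi|^2}.
$$
The supremum is over nonzero $H^2$ solutions of $(H-\lambda)\psi=0$ outside $B(x,L)$. The denominator is the flux leaving the ball, so a large $Q$ signals a trapped wave. Our main estimate says that this is rare.

**Lemma 5.** *If $\nu_0$ is small enough, then $\mathbb P(Q(o)>t)\le C_k\,t^{1-1/\gamma}$ for all $t>0$. In particular, $\mathbb E\,Q(o)^2\le C_k$.*

We prove this in Section 5. To apply it, let $\chi=\chi_x=r^{1/2}1_{r\le1}$.

**Lemma 6.** $\|\chi G(\lambda)\chi\|\le C_k(1+Q(x))$.

*Proof.* Let $\psi=G\chi f$, with $\|f\|=1$. Then (4) holds with the extra term $-J^{1/2}\chi f$. Put $P=\|u'\|^2+k^2\|u\|^2$. By (6) and the monotonicity of $\sinh^2r\,\Lambda$,
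$$
\big(\sinh^2r\,F-c_d\|u\|^2\big)'\ge\tfrac12\sinh(2r)\,P-C\|J^{1/2}\chi f\|^2 .
$$
The bracket tends to zero along a sequence $r\to0$, since $|\nabla\psi|^2$ and $|\psi|^2/r$ are integrable. Also $(\sinh^2r\,\|u\|^2)'\le C\sinh(2r)P$. As $L$ is large, this allows us to absorb $c_d\|u(L)\|^2$. Hence
$$
\sinh^2L\;F(L)\ge\tfrac14\int_0^L\sinh(2r)P\,dr-C\ge c\|\chi\psi\|_{L^2(X)}^2-C .
$$
On the other hand, $F(L)\le Q\,\eta\|\psi\|_{L^2(X)}^2=Q\operatorname{Im}\langle\chi f,\psi\rangle\le Q\|\chi\psi\|_{L^2(X)}$. ∎

*Proof of Theorem 4.* Lemmas 5 and 6 give
$$
\mathbb E\|\chi_oG(\lambda)\chi_o\|^2\le C_k.\tag{7}
$$
By Fatou's lemma and Theorem 1, almost surely every vector $\chi_of$ has purely absolutely continuous spectral measure in the stated range. The same holds with $o$ replaced by almost any $x$, and the vectors $\chi_xf$ span a dense subspace.

To exclude gaps, work on an energy interval where $L$ is constant. Solve the exterior Dirichlet problem with $u(L,\cdot)=1$. Then $F(L)\ge k^2$, so $\eta\int|\psi|^2\ge k^2/Q(o)$. By Fatou's lemma, almost surely $\limsup_{\eta\downarrow0}\eta\int|\psi|^2>0$ for almost every $E$.

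In a gap of $H$, however, the exterior Dirichlet operator has discrete spectrum, by the decomposition principle [DL]. There $\eta\int|\psi|^2\to0$ for almost every $E$. So there is no gap. ∎

## 5. Bounding $Q$

Fix $t$ and $n$. Call $x$ a *source* if there is an exterior $H^2$ solution about $x$ with
$$
F(L)=1,\qquad\eta\int|\psi|^2\le1/t,\qquad\|\psi\|_{H^1}\le n .
$$
Let $q$ be the probability that $o$ is a source. It suffices to prove $q\le C_kt^{1-1/\gamma}$ uniformly in $n$. We may assume $q>0$.

For each source and each orthonormal frame at it, choose such a solution $\psi_x$ as a measurable function of the medium seen from that frame. Put $\psi_x=0$ at all other points. Expectations and integrals over $x$ tacitly include the average over frames, so (1) applies to everything built from this family. Functions attached to $x$ are taken to vanish for $r<L$.

For a family of functions $f=(f_x)$, we write
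$$
[f]=\mathbb E\iint f_o\,dr\,d\theta=\mathbb E\int_X\frac{f_x(o)}{J_x(o)}\,dx .\tag{8}
$$
The second equality is (1). Define the energy densities
$$
\mathsf e_\perp=|\nabla_\perp u|^2,\qquad \mathsf e=|u'|^2+k^2|u|^2+\mathsf e_\perp ,
$$
and the smoothed total intensity
$$
I(y)=\int_Xdx\iint\big(\cosh d(y,z)\big)^{-2db}\,e^{-\epsilon r}\,\mathsf e_x(z)\,dr\,d\theta,\qquad z=(r,\theta).
$$
By (1), $\mathbb EI(o)<\infty$, and almost surely $I>0$ if $o$ is a source. When $I$ is not identically zero, the gradient and Hessian of $\log I$ are bounded by $C$.

We weight each wave so as to favour places where the total intensity is low. Let $\zeta$ increase smoothly from $0$ to $1$ on $[1,2]$, and define
$$
\log\omega_x(y)=-\epsilon r-\gamma\,\zeta(r/L)\log I(y)-\gamma\big(1-\zeta(r/L)\big)\log I(x).
$$
Then $\omega\asymp e^{-\epsilon r}I^{-\gamma}$, and $\omega$ is constant on the sphere $r=L$. The first two derivatives of $\log\omega$ are $O(\gamma)$. The quantity we estimate is
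$$
M=[\omega\mathsf e]\asymp\mathbb E\,I(o)^{1-\gamma}.\tag{9}
$$
The comparison follows from (1), since the kernel defining $I$ decays faster than volumes grow.

We have $F\le\int\mathsf e\,d\theta$ and $F'\ge-\epsilon\int\mathsf e\,d\theta$. So each source has energy at least $1/2$ in the shell $L\le r\le L+1$. Hence $I(o)\ge c_k\sigma$, where $\sigma$ is the volume of the set of sources in $B(o,1)$. Since $\sigma\le C$ and $\mathbb E\sigma\ge cq$, we get $M\ge c_kq$. Lemma 5 will therefore follow from
$$
M\le C_k(q/t)^{1-\gamma}.\tag{10}
$$

The first ingredient says that the waves are mostly radial, with slowly varying outgoing and incoming amplitudes. These amplitudes are
$$
U=(U_+,U_-),\qquad U_\pm=\sqrt{\omega/2}\;(ku\mp iu')\,e^{\mp ikr}.
$$

**Lemma 7.** *There is a family of $\mathbb C^2$-valued $H^1_{\rm loc}$ functions $A=(A_+,A_-)$ such that*
$$
\big[\,|U-A|^2+|\nabla A|^2+\omega\mathsf e_\perp+\omega\mathsf e\,1_{r\le3L}\big]\le\nu^4M.\tag{11}
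$$
*Moreover,*
$$
[-\omega\mathsf e\,(\log I)']\le C\nu M.\tag{12}
$$

The proof is in Section 6. Since $|U|^2=\omega(\mathsf e-\mathsf e_\perp)$, the densities $|A|^2$ and $\omega\mathsf e$ differ by at most $C\nu^2M$ in $L^1$. Define a probability measure on pairs $(x,y)$, together with the medium, by
$$
\mathbf P(\mathcal B)=[\,|A|^21_{\mathcal B}]\,/\,[\,|A|^2].
$$
For $f\ge0$ and $s>0$ we have
$$
\mathbf P(f>s|A|^2)\le C[f]/(sM).\tag{13}
$$

The *shadow* $\mathrm{Sh}_x(y)$ is the set of $z$ for which the segment from $x$ to $z$ meets $B(y,3)$. Put
$$
f^\sharp(y)=J(y)\iint_{\mathrm{Sh}_x(y)}e^{-d(y,z)/2}f(z)\,dr\,d\theta .
$$
For fixed $z$, the relevant $y$ lie in a tube about a geodesic. Therefore $[f^\sharp]\le C[f]$.

Call $(x,y)$ *plane* if $r(y)\ge3L$, $A(y)\ne0$, and
$$
\int_{B(y,2)}|U(z)-A(y)|^2dz+(\omega\mathsf e_\perp)^\sharp(y)\le\nu^3|A(y)|^2,\qquad(\omega\mathsf e)^\sharp(y)\le\nu^{-1}|A(y)|^2.\tag{14}
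$$
Call it *standing* if, in addition,
$$
k\eta\,\omega(y)J(y)\int_{\mathrm{Sh}_x(y)}|\psi|^2\le\nu|A(y)|^2.\tag{15}
$$

By (G2), $J$ varies by a bounded factor on balls of fixed radius away from $x$. Also the shift $z\mapsto z_s$ preserves $dr\,d\theta$. The Poincaré inequality on balls and integration along rays thus give, for fixed $\rho$,
$$
\Big[1_{r\ge 3L}\int_{B(y,\rho)}|A(z_s)-A(y)|^2dz\Big]\le C(\rho)(1+s)^2\nu^4M\qquad(s\ge0).\tag{16}
$$
From (11), (13) and (16), a pair is plane with $\mathbf P$-probability at least $1-C\nu$.

Finally, call $(x,y)$ *$\rho$-good* if $r(y)\ge3L$ and the following holds for all $z\in B(y,\rho)$ outside a set of volume $\sqrt\nu$:
$$
(x,z_L)\text{ is standing},\qquad|A(z_L)-A(y)|\le\nu|A(y)| .
$$
The second ingredient is deterministic. We prove it in Section 7.

**Lemma 8.** *For every $\beta>0$ there is $\rho$ such that the following holds when $\nu_0$ is small enough and, in case (i), $k_0$ is large enough. If $(x_1,y)$ and $(x_2,y)$ are $\rho$-good, then $x_1$ and $x_2$ subtend an angle less than $\beta$ at $y$.*

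*Proof of Lemma 5.* Suppose first that
$$
\mathbf P(\text{plane but not standing})>\nu.\tag{17}
$$
Let
$$
Z=k\eta\int_Xe^{-\epsilon d(x,o)}\int_{\mathrm{Sh}_x(o)}|\psi_x|^2\,dx .
$$
By (1) and the tube estimate, $\mathbb EZ\le Ckq/(\epsilon t)$.

Integrate $|A_x(o)|^2/J_x(o)$ over those $x$ for which $(x,o)$ is plane but not standing. By (14), the result is at most $CI(o)^{1-\gamma}$. Since (15) fails, it is also at most $C\nu^{-1}I(o)^{-\gamma}Z$. So (8) gives
$$
\nu M\le C\nu^{-1}\,\mathbb E\,I(o)^{-\gamma}\min(I(o),Z)\le C\nu^{-1}(\mathbb EZ)^{1-\gamma}.
$$
This is (10).

It remains to show that (17) must hold. Suppose it fails. Then a pair is standing with probability at least $1-C\nu$. Fix a large constant $T$, put $\beta=e^{-bT}$, and take $\rho$ from Lemma 8. Below, $c$ and $C$ do not depend on $T$, and $o(1)$ refers to $\nu_0\to0$ at fixed $T$.

The exceptional set in the definition of a good pair has mean volume at most $C(\rho)\nu$. For the amplitude condition, this follows from (16) and $L^2\le1/\nu$. Where that condition holds, we may replace $|A(y)|^2$ by $2|A(z_L)|^2$ and use the bound on the probability of non-standing pairs. Hence a pair is $\rho$-good with probability $1-o(1)$.

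Call a pair *very good* if it is $\rho$-good and
$$
\int_{B(y_{-T},1)}|U(z)-A(y)|^2dz\le\nu|A(y)|^2 .
$$
By (11), (13) and (16), this too has probability $1-o(1)$. Let
$$
\mu(y)=\int_{\{x:\ (x,y)\text{ very good}\}}\frac{|A_x(y)|^2}{J_x(y)}\,dx .
$$
By (8) and (9), the probability that $(x,y)$ is very good and $\mu(y)\le e^{-T/2}I(y)^{1-\gamma}$ is at most $Ce^{-T/2}$.

Now fix $y$. By Lemma 8, the points $y_{-T}$ belonging to its different very good sources lie within distance $1$ of each other. For each of these sources, $J(y_{-T})\le e^{-T}J(y)$ by (G1). Their contributions to $I$ add up, so every very good pair satisfies
$$
I(y_{-T})\ge c\,e^{T}\mu(y)\,I(y)^\gamma .
$$
Consequently
$$
\log I(y_{-T})-\log I(y)\ge T/2-C
$$
with probability at least $1-Ce^{-T/2}-o(1)$. The left side is always at least $-CT$. For large $T$ and small $\nu_0$, its $\mathbf P$-mean is therefore at least $T/4$.

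But this mean is also the mean of $-\int_0^T(\log I)'(y_{-s})\,ds$. By (11), a shift by $s$ changes the density $|A|^2$ by at most $Cs\nu^2M$ in $L^1$. So (12) bounds the mean by $CT(\nu+T\nu^2)=o(1)$. This contradiction proves (17), and with it the lemma. ∎

## 6. Energy identities: proof of Lemma 7

Put $\mathcal F(r)=\int\omega(\mathsf e-2\mathsf e_\perp)\,d\theta$. Differentiate, use (4), and integrate by parts on the sphere. With (G1), this gives
$$
\mathcal F'\ge\int\Big(\omega'(\mathsf e-2\mathsf e_\perp)+2\omega\mathsf e_\perp+2\operatorname{Re}\,\overline{u'}\,(\nabla_\perp\omega\cdot\nabla_\perp u+\omega Wu)\Big)d\theta .
$$
Since $|\nabla\omega|\le C\gamma\omega$, $|W|\le\epsilon k$ and $C\gamma^2\le\epsilon$, we get
$$
\mathcal F'\ge\int\omega\Big(\mathsf e_\perp+\big((\log\omega)'-2\epsilon\big)\mathsf e\Big)d\theta.\tag{18}
$$
The function $\mathcal F$ is integrable. Also $\mathcal F(L)\ge0$, because $\omega$ is constant on that sphere. Thus
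$$
[\omega\mathsf e_\perp]+[\omega\mathsf e(\log\omega)']\le2\epsilon M.\tag{19}
$$
In particular, $[\omega\mathsf e_\perp]\le C\gamma M$. Integrating (18) from $r$ to infinity gives $\mathbb E\mathcal F(r)\le C\gamma M$ for every $r$. Therefore
$$
[\omega\mathsf e\,1_{r\le L+s}]\le C\gamma(1+s)M.\tag{20}
$$
For $r\ge2L$ we have $(\log\omega)'=-\epsilon-\gamma(\log I)'$. So (19) and (20) bound the left side of (12) by $C(\epsilon/\gamma+\gamma L)M$. This proves (12).

So far we know that transverse frequencies are mostly small compared with $k$. We need them to be small compared with $1$. Let
$$
v=\zeta(r-L+1)\sqrt\omega\,u,\qquad Y=(kv,v').
$$
Then $v''=(\Lambda-k^2)v+h$, where
$$
|h|+|Y-\sqrt\omega\,(ku,u')|\le C(\gamma+1_{r\le L+1})\sqrt{\omega\mathsf e}.
$$
By (19) and (20),
$$
\mathbb E\int\big(\|h\|^2+\|h\|\|Y\|+\langle v,\Lambda v\rangle\big)dr\le C\gamma M.\tag{21}
$$

For $\tau>0$ put $N_\tau=\tau(\Lambda+\tau)^{-1}$ and $B_\tau=N_\tau(1-N_\tau)$. By (5),
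$$
2B_\tau\le N_\tau'\le CB_\tau .
$$
Using $N_\tau(\Lambda+\tau)=\tau$, we find
$$
\begin{aligned}
&\big(\langle v',N_\tau v'\rangle+(k^2+\tau)\langle v,N_\tau v\rangle-\tau\|v\|^2\big)'\\
&\qquad=\langle v',N_\tau'v'\rangle+(k^2+\tau)\langle v,N_\tau'v\rangle+2\operatorname{Re}\langle v',N_\tau h\rangle .
\end{aligned}
$$
The left side integrates to zero. Hence, uniformly in $\tau$,
$$
\mathbb E\int\langle Y,B_\tau Y\rangle\,dr\le C\gamma M.\tag{22}
$$

For the highest frequencies, let $D=1-N_{k^2}$. Then $k^2\langle v,Dv\rangle\le\langle v,\Lambda v\rangle$. Integration by parts in $r$ gives
$$
\int\langle v',Dv'\rangle\,dr\le\int\Big(C\|D^{1/2}v\|\,\|D^{1/2}v'\|+k^2\langle v,Dv\rangle+\|v\|\|h\|\Big)dr .
$$
So $\mathbb E\int\langle Y,DY\rangle dr\le C\gamma M$, by (21). Since
$$
1-N_\gamma=D+\int_\gamma^{k^2}B_\tau\,\frac{d\tau}\tau ,
$$
it follows from (22) that
$$
\mathbb E\int\langle Y,(1-N_\gamma)Y\rangle\,dr\le C\gamma LM.\tag{23}
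$$

Define $A_\pm=2^{-1/2}N_\gamma(kv\mp iv')e^{\mp ikr}$. By (20) and (23), $[\,|U-A|^2]\le C\gamma LM$. Also $\|\nabla_\perp A\|^2\le\gamma\|Y\|^2$. Finally,
$$
\|A'\|\le\|N_\gamma'Y\|+\|N_\gamma(\Lambda v+h)\|\le C\|B_\gamma^{1/2}Y\|+\gamma\|v\|+\|h\| .
$$
Thus the left side of (11) is at most $C\gamma LM\le\nu^4M$. ∎

## 7. Two standing waves: proof of Lemma 8

An index $j=1,2$ marks quantities belonging to the source $x_j$. Let $f=r_1-r_2$, and let $\vartheta$ be the angle between $\nabla r_1$ and $\nabla r_2$. Rays and shifts $z_s$ refer to $x_1$. We first show that current conservation locks the phases of two nearly parallel standing waves.

**Lemma 9.** *Suppose $(x_1,y)$ and $(x_2,y)$ are standing. Suppose also that $\vartheta(z_s)\le e^{-L/2}$ for all $z\in B(y,2)$ and $s\ge0$. Then, at $y$, we have $|A_{j,-}/A_{j,+}|=1+O(\nu)$ and*
$$
e^{2ikf}=\frac{A_{1,-}}{A_{1,+}}\,\frac{A_{2,+}}{A_{2,-}}+O(\nu).
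$$

*Proof.* Normalize
$$
\Psi_j=\frac{(\omega_j(y)J_j(y))^{1/2}}{|A_j(y)|}\,\psi_j,\qquad a_j=\frac{A_j(y)}{|A_j(y)|}.
$$
In polar coordinates about $x_1$, take $\varphi=\zeta(r-r(y)+1)\,\varphi_0(\theta)$. Here $\varphi_0$ is a bump function of radius one about $y$ on the sphere through $y$. The support of $\varphi$ lies in both shadows of $y$. The function $\varphi'\ge0$ is supported in $B(y,2)$ and has integral of order one. By (G1), $|\nabla_\perp\varphi|\le Ce^{-d(y,\cdot)}$.

Green's identity and (15) give
$$
k\int\nabla\varphi\cdot(\overline{\Psi_1}\,\nabla\Psi_2-\Psi_2\nabla\overline{\Psi_1})=2ik\eta\int\varphi\,\overline{\Psi_1}\Psi_2=O(\nu).\tag{24}
$$
The potential has cancelled exactly.

By (14) and (6),
$$
\int_{\operatorname{supp}\varphi}e^{-d(y,\cdot)}\big(k^2|\Psi_j|^2+|\nabla\Psi_j|^2\big)\le\frac C\nu,\qquad
\int_{\operatorname{supp}\varphi}e^{-d(y,\cdot)}|\nabla_\perp\Psi_j|^2\le C\nu^3 .
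$$
The smallness of $\vartheta$ allows us to take $\nabla_\perp$ with respect to $x_1$ for both $j$. So the transverse part of the left side of (24) is $O(\nu)$.

In the radial part, we may differentiate $\Psi_2$ along $\nabla r_2$ instead of $\nabla r_1$, with error $O(\nu)$. The derivatives of the factors $J_j^{-1/2}$ contribute a multiple of $\Delta r_1-\Delta r_2$, which is $O(\nu)$ by (G3). For the remaining terms we use the identity
$$
k\sqrt{\omega_1\omega_2}\,(\overline{u_1}u_2'-\overline{u_1'}u_2)=i\big(\overline{U_{1,+}}U_{2,+}e^{-ikf}-\overline{U_{1,-}}U_{2,-}e^{ikf}\big).
$$
On $B(y,2)$, the function $kf$ is constant up to $O(\nu)$, and (14) lets us replace $U_j$ by $A_j(y)$. The other factors are positive, and their integral is of order one. Hence
$$
\overline{a_{1,+}}\,a_{2,+}e^{-ikf(y)}-\overline{a_{1,-}}\,a_{2,-}e^{ikf(y)}=O(\nu).
$$
The same computation with both waves equal gives $|a_{j,+}|^2-|a_{j,-}|^2=O(\nu)$. Both assertions follow. ∎

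Next we show that $e^{2ikf}$ cannot be nearly constant. From here on, constants may depend on $\beta$.

**Lemma 10.** *Suppose $r_1(y),r_2(y)\ge3L$ and $\vartheta(y)\ge\beta$. There is a ball $B\subset B(y,2)$ of radius $c$ such that $c\le\vartheta\le\pi-c$ on the doubled ball $2B$, and such that, for every $w\in\mathbb C$,*
$$
\operatorname{vol}\{z\in B:\ |e^{2ikf(z_L)}-w|\ge c\}\ge c/L .
$$

*Proof.* By comparison with curvature $-1$, we have $\vartheta\le\pi-c$ at distance at least $1/2$ from the segment joining $x_1$ and $x_2$. The closed unit ball about $y$ contains such a point. Since $\vartheta$ is Lipschitz, we can find $B$ with the stated bounds on $\vartheta$.

Along a ray we have $(\cos\vartheta)'=\nabla^2r_2(\nabla r_1,\nabla r_1)$. Thus
$$
-C\sin\vartheta\le\vartheta'\le-\sin\vartheta,\qquad f'=1-\cos\vartheta,\qquad|\nabla_\perp f|=\sin\vartheta.\tag{25}
$$
In particular, $\vartheta(z_s)\le Ce^{-s}$ for $z\in2B$. It suffices to prove the corresponding area bound on each sphere about $x_1$ that meets $\frac14B$.

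In case (ii), $f$ is a monotone function of the polar angle measured from the axis through $x_1$ and $x_2$. Also $\vartheta(z_L)\asymp e^{-L}$, while the shift expands the sphere by a factor $\asymp e^L$. So $f(z_L)$ has derivative of order one along each meridian through $B$. Since $k$ is bounded below, the claim follows.

In case (i), put
$$
\vartheta_0=k^{-1/2-\alpha/8},\qquad\ell=(k\vartheta_0)^{-1}.
$$
By (25), each ray through $\frac12B$ has $c\vartheta_0\le\vartheta\le\vartheta_0$ after some integer time $s\le L$. One value of $s$ works for a fraction at least $c/L$ of these rays. Among the resulting points, choose a maximal $2\ell$-separated set on their sphere. The discs of radius $\ell$ about the chosen points are disjoint. By (G2), they also account for a fraction at least $c/L$ of the rays through $B$.

On each disc $\vartheta\le C\ell$. So the Hessian of $f$ there is $O(\ell^\alpha)$, by (G3). Since $k\ell^{2+\alpha}\le k^{-\alpha/8}$, the function $2kf$ is, up to $o(1)$ as $k\to\infty$, an affine function with slope of order $1/\ell$. Thus $|e^{2ikf}-w|\ge c$ on a fixed fraction of each disc.

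The Hessian bound also gives $\vartheta\le C\vartheta_0$ on the disc. By (25), $kf$ then changes by only $O(k\vartheta_0^2)=o(1)$ along the rest of each ray. ∎

*Proof of Lemma 8.* Suppose $\vartheta(y)\ge\beta$, and take $B$ from Lemma 10. For $z\in B$, let $\tilde z$ be the point reached by moving a distance $L$ from $z_L$ towards $x_2$. The angle at $z$ between $x_2$ and $z_L$ is at least $c$. So the segment joining these two points passes within distance $C$ of $z$. Hence $\tilde z\in B(y,\rho)$ for some $\rho=\rho(\beta)\ge2$.

The map $z\mapsto\tilde z$ is injective, and its Jacobian is
$$
\frac{J_1(z_L)}{J_1(z)}\,\frac{J_2(\tilde z)}{J_2(z_L)} .
$$
This is of order one. Indeed, $J_2(\tilde z)\asymp J_2(z)$, and along the ray (G2) and (G3) give
$$
(\log J_1-\log J_2)'=\Delta r_1-\Delta r_2+O(\vartheta)=O(e^{-\alpha s}).
$$

Now suppose both pairs are $\rho$-good. For all $z\in B$ outside a set of volume $C\sqrt\nu$, both $(x_j,z_L)$ are standing, and $A_j(z_L)=A_j(y)+O(\nu|A_j(y)|)$. The rays through $B(z_L,2)$ come from $2B$, so Lemma 9 applies at $z_L$. It gives
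$$
e^{2ikf(z_L)}=w+O(\nu),
$$
where $w$ depends only on $A_1(y)$ and $A_2(y)$. Since $L\sqrt\nu$ is small, this contradicts Lemma 10. ∎

This completes the proof of Theorem 4. The constants were chosen in the order $T$, $\beta$, $\rho$, $\nu_0$, and finally $k_0$ or $a$.

## 8. Closed manifolds

The constant in (7) does not depend on the medium. This has a consequence involving no randomness.

**Corollary 11.** *Let $\mathcal M$ be a closed manifold of injectivity radius $R$, and let $V$ be any potential on it. Suppose their lifts satisfy the geometric and potential bounds of Theorem 4 (i) or (ii). Let $\mathcal I$ be a compact interval in the corresponding open half line. Then orthonormal eigenfunctions $\varphi_j$ of $H_{\mathcal M}=-\Delta+V$, with eigenvalues $E_j$, satisfy*
$$
\sum_{E_j\in\mathcal I}\int_{\mathcal M}\|\chi_x\varphi_j\|^4\,dx\le C\,R^{-1/2}\operatorname{vol}(\mathcal M)\qquad(R\ge C).
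$$
*Here $C$ depends only on $\mathcal I$ and the constants in those bounds.*

An eigenfunction localized in a ball of fixed radius contributes a fixed positive amount to this sum. So, whatever potential is chosen within these bounds, at most $O(R^{-1/2}\operatorname{vol}\mathcal M)$ eigenfunctions in $\mathcal I$ are localized in this way.

*Proof.* Split $\mathcal I$ into $O(R)$ intervals of length at most $1/R$, with centres $E^{(m)}$ and spectral projections $\Pi_m$. Each $\Pi_m$ is dominated by an even nonnegative function of $(H_{\mathcal M}+\|V\|_\infty)^{1/2}$, formed from two translates of a fixed Schwartz function at scale $1/R$. We choose it with Fourier transform supported in $[-R/2,R/2]$.

By finite propagation speed, its compression by $\chi_x$ can be computed on the universal cover. There it is dominated by $CR^{-1}\operatorname{Im}G(E^{(m)}+i/R)$. The cover with a uniform base point is stationary, so (7) gives
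$$
\int_{\mathcal M}\sum_m\|\chi_x\Pi_m\chi_x\|^2dx\le CR^{-1}\operatorname{vol}(\mathcal M).
$$
Finally, $\|\chi_x\varphi_j\|^2\le\max_m\|\chi_x\Pi_m\chi_x\|$, and the heat kernel bound gives $\sum_{E_j\in\mathcal I}\|\chi_x\varphi_j\|^2\le C$. The result follows from the Cauchy–Schwarz inequality. ∎

## References

[AB] M. Abért and I. Biringer, *Unimodular measures on the space of all Riemannian manifolds*, Geom. Topol. 26 (2022).

[AL] D. Aldous and R. Lyons, *Processes on unimodular random networks*, Electron. J. Probab. 12 (2007).

[AS] N. Anantharaman and M. Sabri, *Quantum ergodicity on graphs: from spectral to spatial delocalization*, Ann. of Math. 189 (2019).

[ASW] M. Aizenman, R. Sims and S. Warzel, *Stability of the absolutely continuous spectrum of random Schrödinger operators on tree graphs*, Probab. Theory Related Fields 136 (2006).

[AW] M. Aizenman and S. Warzel, *Resonant delocalization for random Schrödinger operators on tree graphs*, J. Eur. Math. Soc. 15 (2013).

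[BO] S. Becker and I. Oltman, *Disorder on the hyperbolic square lattice I: Anderson delocalization and absolutely continuous spectrum*, arXiv:2609.20798.

[Br] M. Brin, *Ergodicity of the geodesic flow*, appendix to W. Ballmann, Lectures on Spaces of Nonpositive Curvature, Birkhäuser, 1995.

[Da] K. Datchev, *Quantitative limiting absorption principle in the semiclassical limit*, Geom. Funct. Anal. 24 (2014).

[DL] H. Donnelly and P. Li, *Pure point spectrum and negative curvature for noncompact manifolds*, Duke Math. J. 46 (1979).

[Do] D. Dolgopyat, *On decay of correlations in Anosov flows*, Ann. of Math. 147 (1998).

[DS] R. Drogin and C. K. Smart, *The regular tree Anderson model at low disorder*, arXiv:2511.10564.

[FHS1] R. Froese, D. Hasler and W. Spitzer, *Absolutely continuous spectrum for the Anderson model on a tree: a geometric proof of Klein's theorem*, Comm. Math. Phys. 269 (2007).

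[FHS2] R. Froese, D. Hasler and W. Spitzer, *Absolutely continuous spectrum for a random potential on a tree with strong transverse correlations and large weighted loops*, arXiv:0809.4197.

[JL] V. Jakšić and Y. Last, *Extended states on the Bethe lattice revisited*, arXiv:2610.11611.

[Ka] T. Kato, *Growth properties of solutions of the reduced wave equation with a variable coefficient*, Comm. Pure Appl. Math. 12 (1959).

[Kl] A. Klein, *Extended states in the Anderson model on the Bethe lattice*, Adv. Math. 133 (1998).

[KLW] M. Keller, D. Lenz and S. Warzel, *Absolutely continuous spectrum for random operators on trees of finite cone type*, J. Anal. Math. 118 (2012).

[O] OpenAI, *Absolutely continuous spectrum for weak-disorder Anderson models in dimensions at least three*, preprint (2026), github.com/openai/math.

[S] B. Simon, *$L^p$ norms of the Borel transform and the decomposition of measures*, Proc. Amer. Math. Soc. 123 (1995).
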